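# The fully nonlinear Yamabe problem beyond the variational case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence and compactness for the $\sigma_k$-Yamabe problem on closed $k$-admissible manifolds of dimension $n\le 2k+7$, with the usual exception of the round sphere for compactness. We prove the same for all $n$ and $k$ when the Weyl tensor satisfies $|W|+|\nabla W|>0$, a generic condition. The results hold for general concave curvature functions.

## 1. Introduction

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$. Regard the Schouten tensor
$$A_g=\frac1{n-2}\Big(\mathrm{Ric}_g-\frac{\mathrm{Scal}_g}{2(n-1)}g\Big)$$
as an endomorphism, and put $J_g=\operatorname{tr}A_g$. Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}\subset\mathbb R^n$.

Throughout, $\Gamma$ is an open convex symmetric cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$. The function $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric, concave and homogeneous of degree one. It satisfies $f>0$ and $\partial_if>0$ in $\Gamma$, and $f=0$ on $\partial\Gamma$. We normalize $f(1,\dots,1)=n$, so that $f\le\sigma_1$ by concavity.

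Write $F(A)=f(\lambda(A))$, and call $g$ *admissible* if $\lambda(A_g)\in\Gamma$ everywhere. Put $\kappa=\frac{n-2}2$ and $g_u=u^{2/\kappa}g$. The fully nonlinear Yamabe problem is to solve
$$F(A_{g_u})=\tfrac n2,\qquad g_u\text{ admissible}.\tag{1}$$
Existence and compactness for (1) are Problems 1.1 and 1.2 of Li–Nguyen [LN]. Viaclovsky's $\sigma_k$-Yamabe problem is the case $f=c\,\sigma_k^{1/k}$, $\Gamma=\Gamma_k$.

### Previous results

* For $k=1$, existence is due to Yamabe, Trudinger, Aubin and Schoen. Compactness holds for $n\le24$ [LZ, M, KMS] and fails for $n\ge25$ [Br, BM].
* On locally conformally flat manifolds, existence and compactness are due to Guan–Wang and Li–Li [GuW, LL].
* For $k\ge n/2$, both hold by work of Chang–Gursky–Yang, Gursky–Viaclovsky, Trudinger–Wang and Li–Nguyen [CGY, GV, TW, LN]. The last paper covers all cones that force $\mathrm{Ric}\ge0$.
* For $k=2$, existence is due to Ge–Wang and Sheng–Trudinger–Wang [GeW, STW]. Deng–Lu–Wei [DLW] recently disproved compactness for $n\ge27$. The compactness theory for $n\ge5$ has remained incomplete; see [DL].

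For $k\ge3$ the equation is variational only in the locally conformally flat case [BG]. To my knowledge, existence for general admissible metrics was not known for any pair $(n,k)$ with $3\le k<n/2$.

### New results

**Theorem.** *Let $g$ be admissible, and assume one of the following.*

*(a) $\Gamma\subset\Gamma_k$ for some $k\ge1$ with $n\le2k+7$.*

*(b) $|W_g|+|\nabla W_g|>0$ everywhere on $M$.*

*Then (1) has a smooth positive solution. If $(M,g)$ is not conformal to the round sphere, the set of solutions is compact in $C^\infty$ and bounded away from zero.*

**Corollary.** *For admissible metrics:*

1. *The $\sigma_k$-Yamabe problem is solvable for every $k$ in every dimension $n\le13$.*
2. *For $n\le9$, both problems of [LN] have affirmative answers for every $(f,\Gamma)$.*
3. *Compactness holds for the $\sigma_2$-Yamabe problem when $5\le n\le11$, except on the conformal sphere.*
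4. *For every $n$ and $(f,\Gamma)$, existence and compactness hold for an open dense set of admissible metrics.*

Item 1 uses the known cases $k=1,2$. Items 2 and 3 are (a) with $k=1$ and $k=2$. Item 4 follows from Thom transversality: for $n\ge4$ the bundle of Weyl tensors has rank greater than $n$, so generically $W$ has no zero. For $n=3$, use item 2.

The theorem does not settle existence when $k\ge3$, $n\ge2k+8$, and $W$ and $\nabla W$ have a common zero.

### Method

We use the central idea of Y.Y. Li's paper on local gradient estimates [L]. One rescales where an estimate first fails and normalizes the solution by its own size, however small. The equation then degenerates, and a Liouville argument for the limit gives a contradiction. Section 6 applies this scheme to the neck of a blowing-up solution.

Two further ingredients make it work.

* Concavity turns (1) into the scalar Yamabe equation with a nonnegative source. For $n\ge10$, the weighted source outside the core of a bubble of scale $\varepsilon$ is $O(\varepsilon^{15/2})$ (Section 4).
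* In $\Gamma_k$, the divergence-free tensor $JI-A$ obeys a monotonicity formula like that of a stationary varifold. A source much smaller than $\varepsilon^{n-2k}$ therefore forces the degenerate limit to be Ricci-flat (Section 6).

Balancing the Weyl tensor and the mass against dilations is Schoen's strategy for the scalar equation, developed in [LZ, M, KMS].

## 2. Reduction to an upper bound

Put $p=\frac{n+2}{n-2}$ and $L_g=-\Delta_g+\kappa J_g$, so that $L_gu=\kappa J_{g_u}u^p$. Since $J_g>0$, the conformal Laplacian of every conformal metric has a positive Green function.

Let $b=F(A_g)>0$. Fix a smooth compactly supported $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac2n\max b]$. Consider admissible solutions of
$$F(A_{g_u})=\tfrac n2+t\,b\,\chi(u^{2/\kappa})\,u^{-2/\kappa},\qquad 0\le t\le1.\tag{2}$$

We use three known results.

**(T1) Local estimates** ([L]; [C, Theorem 1(a)]). If $u$ solves (2) and $s^\kappa u\le C_0$ on a small geodesic ball $B_s$, then
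$$s|\nabla\log u|+s^2|\nabla^2\log u|\le C(C_0)\quad\text{on }B_{s/2}.$$
No lower bound on $u$ is needed. The theorem in [C] applies because, after rescaling to the unit ball, the right side becomes $\frac n2\tilde u^{2/\kappa}+ts^2b\chi(s^{-2}\tilde u^{2/\kappa})$, with $\tilde u=s^\kappa u$. This is bounded in $C^2$ as a function of $(x,\log\tilde u)$.

**(T2) Liouville theorem** ([LL, II]). Every positive smooth solution of (1) on Euclidean $\mathbb R^n$ has the form $\big(2\lambda/(1+\lambda^2|x-x_0|^2)\big)^\kappa$.

**(T3) Positive mass theorem** ([SY]; see [BHHSZ] for $n\le19$ and [BW] for all $n$). A complete one-ended scalar-flat manifold that is asymptotically flat of order greater than $\kappa$ has nonnegative ADM mass. The mass vanishes only for Euclidean space. We do not need this in case (b) when $n\ge8$.

The main work is the following bound.

**Proposition 1.** *Assume (a) or (b), and that $(M,g)$ is not conformal to the sphere. Then the solutions of (2) are bounded above, uniformly in $t$.*

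**Proof of the Theorem, given Proposition 1.** The round metric solves (1), so assume $(M,g)$ is not conformal to the sphere. Let
$$B[v]=A_g-\nabla^2v+dv\otimes\nabla v-\tfrac12|\nabla v|^2I=e^{2v}A_{e^{2v}g},$$
and let $\bar v$ be the mean of $v$. For $s\in[0,1]$ consider
$$F(B[v])=\tfrac n2(1-s)e^{2v}+se^{2\bar v}\,b\,\chi\big((1-s)e^{2v}\big),\qquad\lambda(B[v])\in\Gamma.\tag{3}$$

At a minimum of $v$, the left side is at most $b$. Hence $\chi=1$ there, $t:=se^{2\bar v}\le1$, and $\min v\le C$. At a maximum, the left side is at least $b$, so $\max v\ge-C$.

If $s<1$, the function defined by $u^{2/\kappa}=(1-s)e^{2v}$ solves (2). Proposition 1 and (T1) bound $\nabla v$ and $\nabla^2v$, and hence $v$. The right side of (3) is then bounded below by a positive constant, so $\lambda(B[v])$ stays in a compact subset of $\Gamma$. The Evans–Krylov and Schauder estimates bound all derivatives of $v$. At $s=0$ this is the compactness assertion.

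If $s=1$, the inequalities at the extrema give $\bar v=0$. The strong maximum principle then gives $v=0$. The linearization at this solution is $\phi\mapsto-F^{ij}\nabla_{ij}\phi-2b\bar\phi$. It is injective by the same argument, and hence invertible.

Thus (3) defines a smooth family of Fredholm maps of index zero from an open subset of $C^{2,\alpha}$ to $C^\alpha$. Its zero set is compact, and at $s=1$ there is exactly one zero, which is nondegenerate. Invariance of Smale's mod 2 degree [S] gives a solution at $s=0$. ∎

## 3. The highest bubble

We now prove Proposition 1. Suppose $u_i$ solves (2) with $t=t_i$, that $u_i(x_i)=\max u_i\to\infty$, and that $x_i\to x_\infty$. We pass to subsequences freely, take $i$ large, and usually omit the index.

Fix $N=n+10$. The conformal normal coordinates of [LP, §5] provide metrics $g_i=\phi_i^{2/\kappa}g$, converging smoothly to a metric $g_\infty$, with $\phi_i(x_i)=1$ and $d\phi_i(x_i)=0$. In $g_i$-normal coordinates at $x_i$ we have, uniformly in $i$,
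$$g_i=e^h,\qquad hx=0,\qquad \operatorname{tr}h=O(r^N),\qquad h=H_2+H_3+O(r^4).$$
Here $r=|x|$ and $H_d$ is a homogeneous polynomial of degree $d$. Moreover $\mathrm{Scal}=O(r^2)$, and $\mathrm{Ric}$ and the symmetrization of $\nabla\mathrm{Ric}$ vanish at $0$.

Put $\hat u_i=u_i/\phi_i$, and define $\varepsilon$ by $\varepsilon^\kappa u_i(x_i)=2^\kappa$. We will fix a large constant $K$ and then a small constant $r_0\in(0,1)$. On $B_R$, where $R=r_0/\varepsilon$, set
$$\gamma_{jl}(x)=(g_i)_{jl}(\varepsilon x),\qquad V(x)=\varepsilon^\kappa\hat u_i(\varepsilon x),\qquad\hat g=V^{2/\kappa}\gamma.$$
Then $V\le C$, $V(0)=2^\kappa$ and $\nabla V(0)=0$. On each fixed compact set the last term of (2) eventually vanishes. By (T1), elliptic regularity and (T2),
$$V\to U:=w^{-\kappa}\ \text{ in }C^\infty_{\rm loc}(\mathbb R^n),\qquad w:=\tfrac12(1+r^2).$$

Let $z=\frac{r^2-1}{r^2+1}$. Under $r\mapsto1/r$, the function $z$ is odd, while $w/r$ and the measure $w^{-n}r^{n-1}dr$ are invariant. Therefore
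$$\int_0^\infty w^jr^l\,z\,w^{-n}r^{n-1}\,dr\in(0,\infty]\qquad(j,l>0).\tag{4}$$

For trace-free $H$, the linearized Ricci tensor is
$$\mathrm{Ric}'(H)_{jl}=\tfrac12\big(-\Delta H_{jl}+\partial_j(\operatorname{div}H)_l+\partial_l(\operatorname{div}H)_j\big).$$
In our coordinates $\mathrm{Ric}'(H_2)=0$. The tensor $P=\mathrm{Ric}'(H_3)$ is linear in $x$, trace-free and divergence-free, and the cyclic sum of $\partial_mP_{jl}$ vanishes.

We have $A_{w^{-2}\gamma}=w\nabla^2_\gamma w-\frac12r^2I+w^2A_\gamma$ and $\nabla_\gamma^2w=I+\frac12\gamma^{-1}r\partial_r\gamma$. Hence, smoothly on compact sets,
$$A_{w^{-2}\gamma}=\tfrac12I+\mathcal A+O(\varepsilon^4),\qquad \mathcal A=\varepsilon^2wH_2+\varepsilon^3\Big(\tfrac32wH_3+\frac{w^2P}{n-2}\Big).\tag{5}$$
Note that $\operatorname{tr}\mathcal A=0$. Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ of the unit sphere with its probability measure.

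**Lemma 2.** *(i) The mean of $\mathrm{Scal}_{g_i}$ over $|x|=r$ is*
$$-\mu_2r^2-\mu_3r^4+O(\|H_2\|r^4+r^6),\qquad\text{where }\mu_d\ge\|H_d\|^2.$$

*(ii) If $K\ge K(n)$, then $\int_{B_K}|\mathcal A|^2z\,w^{-n}dx\ge0$.*

*Proof.* We first decompose $H_3$. Put $Y=Px$ and $Q=r^2P-x\otimes Y-Y\otimes x$. Since $x\cdot Y=0$, the tensor $Q/r^2$ is the tangential part of $P$, and it is trace-free. The properties of $P$ give
$$\partial_jY_l+\partial_lY_j=P_{jl},\qquad\operatorname{div}Q=-(n+1)Y,\qquad\Delta Q=2(n+1)P.$$
Thus $\mathrm{Ric}'(Q)=-\frac32(n+1)P$, and
$$H_3=H^\circ-\frac{2Q}{3(n+1)},\qquad \mathrm{Ric}'(H^\circ)=0.$$
Since $H^\circ x=0$ and $\operatorname{tr}H^\circ=0$, we have $\mathrm{Ric}'(H^\circ)x=\frac32\operatorname{div}H^\circ$. So $H^\circ$ is divergence-free and harmonic. Being cubic, it is orthogonal on spheres to $P$, and therefore also to $Q$.

(i) We use the standard expansion for trace-free $h$ (see [Br]):
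$$\mathrm{Scal}=\operatorname{div}(\operatorname{div}h-h\operatorname{div}h)+\tfrac12|\operatorname{div}h|^2-\tfrac14|\partial h|^2+O(|h|^2|\partial^2h|+|h||\partial h|^2).$$
The trace of our $h$ adds only $O(r^{N-2})$. Up to this error, the first term has zero spherical mean, because the vector field is tangential. Odd terms also have zero mean. This gives the stated expansion with
$$4\mu_d=\|\partial H_d\|^2-2\|\operatorname{div}H_d\|^2=d(2d+n-2)\|H_d\|^2+2\langle H_d,\mathrm{Ric}'(H_d)\rangle.$$
The second equality follows by averaging $\Delta|H_d|^2$ and $\operatorname{div}(H_d\operatorname{div}H_d)$ over the sphere.

Hence $4\mu_2=2(n+2)\|H_2\|^2$. Also
$$2\langle H_3,P\rangle=-\frac{4\|Q\|^2}{3(n+1)}\ge-3(n+1)\|H_3\|^2,$$
so $4\mu_3\ge9\|H_3\|^2$.

(ii) The $\varepsilon^2$ and $\varepsilon^3$ terms of $\mathcal A$ are orthogonal on spheres by parity. The coefficient of $\varepsilon^3$ has the orthogonal decomposition
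$$\tfrac32wH^\circ+\frac{w^2}{n-2}\Big(P-\frac Q{r^2}\Big)+\frac{w\,[n+1-(n-5)r^2]}{2(n-2)(n+1)}\,\frac Q{r^2}.$$
So the spherical mean of $|\mathcal A|^2$ is a nonnegative combination of
$$w^2r^4,\qquad w^2r^6,\qquad w^4r^2,\qquad w^2r^2[n+1-(n-5)r^2]^2.$$
It suffices to show that each has integral in $(0,\infty]$ against $zw^{-n}r^{n-1}dr$. The first three are covered by (4). With $s=r^2$, the fourth integral is a positive multiple of
$$\int_0^\infty[n+1-(n-5)s]^2(s-1)\,s^{n/2}(1+s)^{1-n}ds.$$
This is $+\infty$ for $n\le10$. For $n\ge11$, the Beta integrals $M_j=\int_0^\infty s^{n/2+j}(1+s)^{1-n}ds$ satisfy $M_{j+1}/M_j=\frac{n+2j+2}{n-2j-6}$ for $j=0,1,2$. The integral therefore equals
$$\frac{48(n-2)(n-3)(2n+5)}{(n-6)(n-8)(n-10)}M_0>0.\qquad∎$$

## 4. The source outside the core is small

Let $c_n=n\kappa/2$, so that $-\Delta U=c_nU^p$. Since $f\le\sigma_1$, equation (2) gives
$$S:=J_{\hat g}-\tfrac n2\ge0.$$
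Set $\psi=V-U$, $\varrho=\sqrt{\det\gamma}$ and $\mathcal L=L_\gamma-c_npU^{p-1}$. Then
$$\mathcal L\psi=\nu-E,\tag{6}$$
where
$$\nu=\kappa SV^p+c_n(V^p-U^p-pU^{p-1}\psi),\qquad E=\kappa J_\gamma U-U'\partial_r\log\varrho.$$
Both terms of $\nu$ are nonnegative. Any other bubbles are absorbed in $\nu$, so we need not locate them.

Put
$$a=\min(n,6)-\tfrac94,\qquad\theta=\min(2a,n-2).$$
Then $0<a<\min(4,n-2)$. For $n\le9$ we have $2a>n-2=\theta$. For $n\ge10$ we have $\theta=2a=\frac{15}2<n-2$. Writing $\langle r\rangle=1+r$, we have on $B_R$
$$|J_\gamma|\le C\varepsilon^4r^2,\qquad|\varrho-1|+r|\partial_r\varrho|\le C(\varepsilon r)^N,\qquad|E|\le CR^{-a}\langle r\rangle^{a-n}.$$

Let $[\phi](r)$ be the mean of $\phi\varrho$ over $|x|=r$. Define
$$m=[V](R)+\int_K^R(r^{2-n}-R^{2-n})[\nu]\,r^{n-1}dr,\qquad D=\|\psi\|_{C^2(B_K)}+R^{-a}.$$
Note that $m>0$ and $D\to0$.

**Lemma 3.** *If $K$ is large and $r_0$ is small, then*
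$$[|\psi|](r)\le C\big(m+D\langle r\rangle^{2-n+a}\big)\qquad(0<r\le R),\tag{7}$$
*with $C$ independent of $i$ and $r_0$. Moreover $D\le C'(m+R^{-a})$, with $C'$ independent of $i$.*

*Proof.* For $r\le K$, (7) is immediate. On $K\le r\le R$, the zeroth-order coefficient of $\mathcal L$ is bounded by $\Pi=C(r^{-4}+\varepsilon^4r^2)$. With a constant independent of $K$ and $r_0$,
$$\sup_{[K,R]}r^2\Pi+\int_K^Rr\Pi\,dr\le C(K^{-2}+r_0^4).\tag{8}$$
Thus $\Phi=r^{2-n+a}$ satisfies $\mathcal L\Phi\ge\frac12a(n-2-a)r^{a-n}$, and $\mathcal L$ obeys the maximum principle on this annulus. We have $\mathcal L\psi\ge-|E|$, with $\psi\ge-D$ on $\partial B_K$ and $\psi\ge-U(R)$ on $\partial B_R$. Hence $\psi\ge-CD\Phi$, and so
$$|\psi|\le\psi+CD\Phi.\tag{9}$$

The divergence theorem gives
$$[\psi](r)=[\psi](R)+\int_0^R\frac{\max(r,s)^{2-n}-R^{2-n}}{n-2}\,[-\Delta_\gamma\psi](s)\,s^{n-1}ds-\int_r^R[\psi\,\partial_r\log\varrho]\,ds.$$
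Let $X=\max_{[K,R]}[|\psi|]/(m+D\Phi)$, and use $-\Delta_\gamma\psi\le\nu+|E|+\Pi|\psi|$ outside $B_K$. For $r\ge K$ the terms are bounded above as follows.

* The boundary term and $\nu$ contribute at most $m$.
* The term $E$ and the region $B_K$ contribute at most $CD\Phi(r)$.
* By (8), the term $\Pi|\psi|$ and the last integral contribute at most $\frac12X(m+D\Phi(r))$.

With (9) this gives $X\le C+\frac12X$, proving (7).

Now suppose $D/(m+R^{-a})\to\infty$. By (5), $F(A_{w^{-2}\gamma})=\frac n2+O(\varepsilon^4)$ on compact sets, because the derivative of $F$ at $\frac12I$ is the trace. Subtract this from the equation for $V$. Then $\psi/D$ solves a linear elliptic equation with smoothly convergent coefficients and right side $O(\varepsilon^4/D)=o(1)$.

By (7) and interior estimates, $\psi/D$ converges in $C^2_{\rm loc}$ to a function $\psi_\infty$ with
$$\Delta\psi_\infty+c_npU^{p-1}\psi_\infty=0,\qquad|\psi_\infty|\le C\langle r\rangle^{2-n+a},\qquad\|\psi_\infty\|_{C^2(B_K)}=1.$$
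The function $\psi_\infty/U$ solves $\Delta\phi+n\phi=0$ on the punctured round sphere. Its singularity is removable because $a<n-2$, so it is a first spherical harmonic. It vanishes together with its gradient at $x=0$, so it is zero. This is a contradiction. ∎

**Proposition 4.** *If $r_0$ is small enough, then:*

*(i) $m\le CR^{-\theta}$.*

*(ii) $H_2\to0$ if $n\ge6$, and $H_3\to0$ if $n\ge8$.*

*(iii) If $n\le9$, then $\limsup_{\rho\to0}\limsup_{i\to\infty}\varepsilon^{2-n}[\psi](\rho/\varepsilon)\le0$.*

*Proof.* The dilation field $Z=zU$ solves $\Delta Z+c_npU^{p-1}Z=0$. We may assume $-Z'\ge cr^{1-n}$ for $r\ge K$. Fix $\rho\in(0,r_0]$, and put $s=\rho/\varepsilon$ and $\zeta=Z-Z(s)$. Green's identity and (6) give
$$|S^{n-1}|\,s^{n-1}|Z'(s)|\,[\psi](s)+\int_{B_s}\zeta\nu\,dv_\gamma-\int_{B_s}\zeta E\,dv_\gamma=\int_{B_s}\psi\,\mathcal L\zeta\,dv_\gamma.\tag{10}$$
The coefficient of $[\psi](s)$ tends to a dimensional constant $c_0>0$.

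Let
$$\Theta=R^{-2a}\int_0^s\langle r\rangle^{2a+1-n}dr.$$
Then $cR^{-2a}\le\Theta\le CR^{-\theta}$, so $R^a\Theta\to0$. Lemma 3 and $D\to0$ give
$$DR^a\Theta+D^2\le o(m)+C\Theta.\tag{11}$$
Below, $c_1$ and $C_1$ are independent of $r_0$.

*The right side of (10).* We have $|\mathcal L\zeta|\le C\varepsilon^4\langle r\rangle^{4-n}+Cs^{2-n}\langle r\rangle^{-4}$. By (7), the right side is at most
$$C_1\rho^4m+CDR^a\Theta+o(m)+o(DR^{2-n+a}).$$
By (11) and Lemma 3, this is at most $C_1\rho^4m+o(m+R^{2-n})+C\Theta$.

*The term with $E$.* Let $I_j=\int_0^sr^jU|\zeta|\,r^{n-1}dr$. By (4), we may assume $\int_0^Kr^jUZ\,r^{n-1}dr>0$ for $j=2,4$. Since $\zeta\to Z$ on $[0,K]$ and $\zeta\ge0$ on $[K,s]$,
$$\int_0^sr^jU\zeta\,r^{n-1}dr\ge cI_j\ge c'>0\qquad(j=2,4).$$
Also $I_4^2\le I_2I_6$ and $\varepsilon^8I_6\le C\Theta$. Lemma 2(i) and Young's inequality now yield
$$-\int_{B_s}\zeta E\,dv_\gamma\ge c\,\mathcal E-C\Theta,\qquad\mathcal E:=\varepsilon^4\|H_2\|^2I_2+\varepsilon^6\|H_3\|^2I_4.$$

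*The term with $\nu$.* Outside $B_K$ we have $\nu\ge0$ and $\zeta\ge c(r^{2-n}-s^{2-n})$.

Inside $B_K$ we expand $F$. Its Hessian at $\frac12I$ is nonpositive, orthogonally invariant, and annihilates $I$. So for some $\beta\ge0$,
$$\operatorname{tr}A-F(A)=\beta|\mathring A|^2+O(|A-\tfrac12I|^3),$$
where $\mathring A$ is the trace-free part. Put $\tau=\varepsilon^2\|H_2\|+\varepsilon^3\|H_3\|$, so that $\tau^2\le C\mathcal E$. By (5), $A_{\hat g}=\frac12I+\mathcal A+O(D)$ on $B_K$. Hence
$$\nu=\kappa\beta|\mathcal A|^2U^p+O(\tau^3+\tau D+D^2)\quad\text{on }B_K.$$
Since $ZU^p=zw^{-n}$, Lemma 2(ii) gives
$$\int_{B_K}\zeta\nu\,dv_\gamma\ge-o(\tau^2)-C(\tau D+D^2).$$

Insert these estimates in (10), using Young's inequality and (11). We obtain
$$(c_0+o(1))[\psi](s)+c_1\int_K^s(r^{2-n}-s^{2-n})[\nu]r^{n-1}dr+c\,\mathcal E\le C_1\rho^4m+o(m+R^{2-n})+C\Theta.\tag{12}$$

Take $\rho=r_0$. Since $[\psi](R)\ge[V](R)-CR^{2-n}$, we can absorb $C_1r_0^4m$ when $r_0$ is small. This gives $m+\mathcal E\le CR^{-\theta}$, proving (i).

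For (ii), note that $\theta>4$ if $n\ge7$, while $\theta=4$ and $I_2\to\infty$ if $n=6$. Likewise $\theta>6$ if $n\ge9$, while $\theta=6$ and $I_4\to\infty$ if $n=8$.

For $n\le9$ we have $m\le C\varepsilon^{n-2}$ and $\Theta\le C\rho^{2a+2-n}\varepsilon^{n-2}$. So (12) gives (iii). ∎

If $n\ge8$, part (ii) shows that $W$ and $\nabla W$ vanish at $x_\infty$. This condition is conformally invariant, so **Proposition 1 holds in case (b) for $n\ge8$**. For smaller $n$, hypothesis (a) holds with $k=1$. It remains to treat (a).

## 5. Dimensions $n\le9$

Let $G$ be the Green function of $L_{g_\infty}$ with pole $x_\infty$, normalized by $G\sim r^{2-n}$. The metric $g^G=G^{2/\kappa}g_\infty$ on $M\setminus\{x_\infty\}$ is complete and scalar-flat. Since $L_{g_\infty}r^{2-n}=O(r^{a-n})$, the barrier $r^{2-n+a}$ and Schauder estimates give
$$G=r^{2-n}\big(1+O_2(r^a)\big).\tag{13}$$
Here $O_2$ includes the corresponding bounds on two derivatives. Both (13) and the next lemma hold in every dimension.

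**Lemma 5.** *Suppose $g^G=\varphi^{2/\kappa}g'$ near infinity. Suppose that, in some coordinates $y$ on the end:*

* *$g'_{jl}-\delta_{jl}$ and $\varphi-1$ are $O_2(|y|^{-\alpha})$ for some $\alpha>\kappa$;*
* *the ADM integrals of $g'$ tend to zero;*
* *the spherical means of $\varphi$ satisfy $\bar\varphi(s)\le1+o(s^{2-n})$.*

*Then $(M,g)$ is conformal to the sphere.*

*Proof.* Quadratic terms do not contribute to the ADM mass. So the mass of $g^G$ is $-c\lim s^{n-1}\bar\varphi'(s)$, with $c>0$. Integrating from infinity shows that it is a positive multiple of $\lim s^{n-2}(\bar\varphi(s)-1)\le0$. By (T3), $g^G$ is Euclidean. Its conformal compactification $(M,g)$ is then the sphere, as in [LP]. ∎

Now let $n\le9$, and put $v_i=(2\varepsilon)^{-\kappa}\hat u_i$. We have $L_{g_i}\hat u_i\ge c_n\hat u_i^p$ and $c_n\int U^p=2^\kappa(n-2)|S^{n-1}|$. Green's representation formula and $V\to U$ therefore give $\liminf v_i\ge G$ away from $x_\infty$. By Fatou's lemma and Proposition 4(iii), the spherical means of $G$ satisfy
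$$\bar G(\rho)\le\rho^{2-n}+o(1)\qquad(\rho\to0).\tag{14}$$

Write $g_\infty=e^h$. By Proposition 4(ii), $h$ vanishes to order at least $2$ if $n\le5$, at least $3$ if $n=6,7$, and at least $4$ if $n=8,9$. Each of these orders exceeds $\kappa$, and so does $a$.

In the coordinates $y=x/|x|^2$ we have
$$g^G=\varphi^{2/\kappa}g',\qquad\varphi=r^{n-2}G,\qquad g'=e^{h(y/|y|^2)}.$$
The ADM integrals of $g'$ tend to zero, because $hy=0$ and $\operatorname{tr}h=O_2(|y|^{-N})$. By (13) and (14), Lemma 5 applies. This contradicts our assumption on $M$, and **proves Proposition 1 for $n\le9$**.

## 6. Case (a) in dimensions $n\ge10$

Take the least $k$ with $n\le2k+7$. Then $\Gamma\subset\Gamma_k$, $2\le k<n/2$, and $\theta=\frac{15}2>n-2k$. Put $q=n-\frac nk$, so that $q<n-2$.

Write $A=A_{\hat g}$ and $J=J_{\hat g}$. The tensor $T=JI-A$ is divergence-free for $\hat g$, by the contracted Bianchi identity. It satisfies the following bounds (compare [GVW]):
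$$0\le T\le\frac{\operatorname{tr}T}q\,I,\qquad\operatorname{tr}T=(n-1)J,\qquad|A|\le J.\tag{15}$$

To check them, fix an eigenvalue $\lambda_1$ of $A$ and let $s$ be the mean of the others. By convexity and symmetry, $(\lambda_1,s,\dots,s)\in\Gamma_k$. Positivity of $\sigma_1$ and $\sigma_2$ gives $s>0$. Positivity of $\sigma_k$ gives $\lambda_1>-\frac{n-k}ks$, that is, $J>qs$. The corresponding eigenvalue of $T$ is $(n-1)s$. Finally, $J^2-|A|^2=2\sigma_2>0$.

### Step 1: the first scale where the bubble approximation fails

Since $(1-\frac\theta n)(n-q)=\frac{n-\theta}k<2$, we can fix $\delta=\delta(n)\in(0,\frac14)$ such that $\ell=(1-3\delta)q$ satisfies
$$\Big(1-\frac\theta n\Big)(n-\ell)<2.\tag{16}$$
We may assume that $r_0$ was chosen small in terms of $\delta$.

Let $r_1\le R$ be the largest radius such that
$$\Big|\log\frac VU\Big|+r\Big|\nabla\log\frac VU\Big|\le\kappa\delta\quad\text{on }B_{r_1}.\tag{17}$$
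Then $r_1\to\infty$, and $V$ is comparable to $r^{2-n}$ for $1\le r\le r_1$. If $r_1<R$, equality holds somewhere on $\partial B_{r_1}$.

Set $r_*=r_1^{\theta/n}$, so that $r_*\to\infty$ and $r_*/r_1\to0$. Proposition 4(i) gives
$$\int_{K<r<2r_*}r^{2-n}SV^p\,dv_\gamma\le CR^{-\theta}\le Cr_*^{-n}.$$
Recall that $S\to0$ on $B_K$, that $J=\frac n2+S$, and that $dv_{\hat g}=V^{p+1}dv_\gamma$. It follows that
$$\int_{B_{2r_*}}SV^p\,dv_\gamma\to0,\qquad\int_{r_*<r<2r_*}J\,dv_{\hat g}\le Cr_*^{-n}.\tag{18}$$

### Step 2: monotonicity

We have $1+\kappa^{-1}r\partial_r\log U=-z$. By (17), on $r_*\le r\le r_1$,
$$\tfrac12\hat g^{-1}\mathrm{Lie}_{r\partial_r}\hat g=(1+\kappa^{-1}r\partial_r\log V)I+O(r_0^2)\le-(1-2\delta)I.$$
Let $\xi(r)\ge0$ be Lipschitz and supported in this annulus, and let $e$ be the $\hat g$-unit radial vector. Testing $\operatorname{div}T=0$ against $\xi\,r\partial_r$ and using $T\ge0$, we get
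$$(1-2\delta)\int\xi\operatorname{tr}T\,dv_{\hat g}\le\int r\xi'\,T(e,e)\,dv_{\hat g}.$$

Take $\xi=r^\ell\eta_1\eta_2$. Here $\eta_1$ rises linearly from $0$ to $1$ on $[r_*,2r_*]$, and $\eta_2$ is a nonincreasing cutoff vanishing at $r_1$. The derivative of $\eta_2$ contributes a nonpositive term. By (15), the derivative of $r^\ell$ contributes at most $(1-3\delta)\int\xi\operatorname{tr}T\,dv_{\hat g}$. The derivative of $\eta_1$ is controlled by (18). Letting $\eta_2\uparrow1$, we obtain
$$\int_{2r_*<r<r_1}r^\ell J\,dv_{\hat g}\le Cr_*^{\ell-n}.$$
Since $\ell<n-2$, this and (16) give
$$\int_{2r_*<r<r_1}JV^p\,dv_\gamma\le Cr_1^{n-2-\ell}r_*^{\ell-n}=Cr_1^{(1-\theta/n)(n-\ell)-2}\to0.\tag{19}$$

### Step 3: the degenerate limit is Ricci-flat

Set
$$\tilde V_i(y)=2^{-\kappa}r_1^{n-2}V(r_1y),\qquad\tilde\gamma_i(y)=\gamma(r_1y),\qquad\rho_1=\lim\varepsilon r_1\in[0,r_0].$$
Then $\tilde\gamma_i$ converges smoothly to a metric $\tilde\gamma$, which is Euclidean if $\rho_1=0$.

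By (17) and (T1), $\log\tilde V_i$ is bounded in $C^2_{\rm loc}(B_1\setminus\{0\})$. It is essential here that (T1) needs no lower bound, since $r_1^\kappa V(r_1y)\to0$. Thus $\tilde V_i$ converges in $C^1_{\rm loc}$ to a function $\tilde V\in C^{1,1}_{\rm loc}(B_1\setminus\{0\})$ comparable to $|y|^{2-n}$.

By scaling, (19) gives $L_{\tilde\gamma_i}\tilde V_i\to0$ in $L^1_{\rm loc}(B_1\setminus\{0\})$. Since $|A|\le J$, the whole Schouten tensor of $\tilde V_i^{2/\kappa}\tilde\gamma_i$ tends to zero in $L^1_{\rm loc}$. That tensor is affine in the second derivatives of $\tilde V_i$, so we can pass to the limit. Hence $L_{\tilde\gamma}\tilde V=0$, the function $\tilde V$ is smooth, and
$$\tilde V^{2/\kappa}\tilde\gamma\ \text{ is Ricci-flat on }B_1\setminus\{0\}.\tag{20}$$

### Step 4: the case $\rho_1=0$

By (20), the Hessian of $\tilde V^{-1/\kappa}$ is a multiple of the identity. So $\tilde V^{-1/\kappa}$ is a multiple of $|y|^2$ plus an affine function. It is comparable to $|y|^2$, and therefore $\tilde V=c|y|^{2-n}$.

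To find $c$, compute the flux through $|y|=\frac12$. We use (18), (19), dominated convergence, and $\int_{B_{r_1}}|J_\gamma|V\le C(\varepsilon r_1)^4\to0$. These give
$$c(n-2)|S^{n-1}|=\lim2^{-\kappa}\int_{B_{r_1/2}}(-\Delta_\gamma V)\,dv_\gamma=2^{-\kappa}c_n\int_{\mathbb R^n}U^p.$$
Thus $c=1$.

The $\tilde V_i$ are positive supersolutions of $L_{\tilde\gamma_i}$ on balls exhausting $\mathbb R^n$. By the weak Harnack inequality, they are locally bounded in $L^1$ away from $0$. They therefore converge as distributions on $\mathbb R^n\setminus\{0\}$ to a nonnegative superharmonic extension of $\tilde V$.

The difference $\tilde V-|y|^{2-n}$ vanishes on the punctured unit ball, so it is superharmonic on all of $\mathbb R^n$. Its lower limit at infinity is nonnegative. By the minimum principle it is nonnegative, and hence identically zero.

Consequently the nonnegative functions $L_{\tilde\gamma_i}\tilde V_i$ tend to zero in $L^1_{\rm loc}(\mathbb R^n\setminus\{0\})$. Since $L_\gamma V\ge c_nV^p$,
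$$\int_{r_1/4<r<4r_1}V^p\,dv_\gamma\to0.\tag{21}$$

We claim that $r_1^\kappa V$ is bounded on $r_1/2\le r\le2r_1$. Suppose instead that $r_1^\kappa V(x')\to\infty$ at points $x'$ of this annulus. Let $x''$ maximize $(r_1/4-|x-x'|)^\kappa V(x)$ on $B_{r_1/4}(x')$. Put
$$s=V(x'')^{-1/\kappa},\qquad s'=\tfrac12\big(r_1/4-|x''-x'|\big).$$
Then $s/s'\to0$, and $V\le2^\kappa V(x'')$ on $B_{s'}(x'')$. By (T1), $V\ge cV(x'')$ on $B_{s/2}(x'')$. Therefore
$$\int_{B_{s/2}(x'')}V^p\,dv_\gamma\ge c\,s^nV(x'')^p=\frac c{V(x'')}\ge c'>0,$$
where the last step uses $V\le C$. This contradicts (21) and proves the claim.

Now (T1) applies on a neighbourhood of $|y|=1$. It shows that $\log\tilde V_i\to\log|y|^{2-n}$ in $C^1$ there. The same holds with $U$ in place of $V$, so the left side of (17) tends to zero on $\partial B_{r_1}$. But $r_1<R$, so equality holds in (17) at some point of that sphere. This is a contradiction.

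### Step 5: the case $\rho_1>0$

Near $x_i$, the functions $v_i=(2\varepsilon)^{-\kappa}\hat u_i$ satisfy
$$v_i(x)=(\varepsilon r_1)^{2-n}\,\tilde V_i\big(x/(\varepsilon r_1)\big).$$
By the weak Harnack inequality, they converge as distributions on $M\setminus\{x_\infty\}$ to some $v\ge0$ with $L_{g_\infty}v\ge0$. By Step 3, on a punctured neighbourhood of $x_\infty$ the function $v$ is smooth and comparable to $r^{2-n}$, and $g'=v^{2/\kappa}g_\infty$ is Ricci-flat.

By Bôcher's theorem, after multiplying $v$ by a positive constant, we have $v=G+\omega$ with $\omega$ smooth near $x_\infty$. Since $L_{g_\infty}\omega\ge0$ on all of $M$, we get $\omega\ge0$.

By (13), $g'$ is an asymptotically flat end of positive order. Because it is Ricci-flat, it has every decay order less than $n-2$ in harmonic coordinates $y$ [Ba, §3]. Its ADM mass is zero, since the mass is a limit of boundary integrals of the Einstein tensor [MT].

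Finally, $g^G=\varphi^{2/\kappa}g'$, where $\varphi=G/v=1-\omega/v$. Both metrics are scalar-flat, so $\varphi$ is $g'$-harmonic. Also $0\le1-\varphi\le C|y|^{2-n}$, and Schauder estimates give the corresponding derivative bounds. Lemma 5 shows that $(M,g)$ is conformal to the sphere, a contradiction.

This completes the proof of Proposition 1, and of the Theorem. ∎

## References

[Ba] R. Bartnik, *The mass of an asymptotically flat manifold*, Comm. Pure Appl. Math. 39 (1986).

[BHHSZ] Y. Bi, T. Hao, S. He, Y. Shi, J. Zhu, *A proof for the Riemannian positive mass theorem up to dimension 19*, arXiv:2603.02769.

[BG] T. Branson, A. R. Gover, *Variational status of a class of fully nonlinear curvature prescription problems*, Calc. Var. PDE 32 (2008).

[Br] S. Brendle, *Blow-up phenomena for the Yamabe equation*, J. Amer. Math. Soc. 21 (2008).

[BM] S. Brendle, F. C. Marques, *Blow-up phenomena for the Yamabe equation II*, J. Differential Geom. 81 (2009).

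[BW] S. Brendle, Y. Wang, *A dimension descent scheme for the positive mass theorem in arbitrary dimension*, arXiv:2604.08473.

[C] S. S. Chen, *Local estimates for some fully nonlinear elliptic equations*, Int. Math. Res. Not. (2005); arXiv:math/0510652.

[CGY] S.-Y. A. Chang, M. Gursky, P. Yang, J. Anal. Math. 87 (2002).

[DL] B. Deng, H. Lu, *Green function asymptotics for the $\sigma_2$-Yamabe problem*, arXiv:2608.17403.

[DLW] B. Deng, H. Lu, J. Wei, *Blow-up phenomena for the $\sigma_2$-Yamabe equation*, arXiv:2607.11067.

[GeW] Y. Ge, G. Wang, *On a fully nonlinear Yamabe problem*, Ann. Sci. École Norm. Sup. 39 (2006).

[GuW] P. Guan, G. Wang, J. Reine Angew. Math. 557 (2003).

[GV] M. Gursky, J. Viaclovsky, Ann. of Math. 166 (2007).

[GVW] P. Guan, J. Viaclovsky, G. Wang, Trans. Amer. Math. Soc. 355 (2003).

[KMS] M. Khuri, F. C. Marques, R. Schoen, *A compactness theorem for the Yamabe problem*, J. Differential Geom. 81 (2009).

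[L] Y.Y. Li, *Local gradient estimates of solutions to some conformally invariant fully nonlinear equations*, Comm. Pure Appl. Math. 62 (2009).

[LL] A. Li, Y.Y. Li, *On some conformally invariant fully nonlinear equations*, I: Comm. Pure Appl. Math. 56 (2003); II: Acta Math. 195 (2005).

[LN] Y.Y. Li, L. Nguyen, *A compactness theorem for a fully nonlinear Yamabe problem under a lower Ricci curvature bound*, J. Funct. Anal. 266 (2014).

[LP] J. Lee, T. Parker, *The Yamabe problem*, Bull. Amer. Math. Soc. 17 (1987).

[LZ] Y.Y. Li, L. Zhang, *Compactness of solutions to the Yamabe problem II*, Calc. Var. PDE 24 (2005).

[M] F. C. Marques, J. Differential Geom. 71 (2005).

[MT] P. Miao, L.-F. Tam, *Evaluation of the ADM mass and center of mass via the Ricci tensor*, Proc. Amer. Math. Soc. 144 (2016).

[S] S. Smale, *An infinite dimensional version of Sard's theorem*, Amer. J. Math. 87 (1965).

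[STW] W. Sheng, N. Trudinger, X.-J. Wang, *The Yamabe problem for higher order curvatures*, J. Differential Geom. 77 (2007).

[SY] R. Schoen, S.-T. Yau, Comm. Math. Phys. 65 (1979); *Positive scalar curvature and minimal hypersurface singularities*, Surveys in Differential Geometry 24.

[TW] N. Trudinger, X.-J. Wang, Calc. Var. PDE 35 (2009); Int. Math. Res. Not. (2010).
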